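\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{ex}[theorem]{Example}
\numberwithin{equation}{section}

\def\FF{\mathbb{F}}\def\GG{\mathbb{G}}\def\HH{\mathbb{H}}
\def\KK{\mathbb{K}}\def\LL{\mathbb{L}}\def\QQ{\mathbb{Q}}
\def\TT{\mathbb{T}}\def\ZZ{\mathbb{Z}}
\def\Qbar{\overline{\QQ}}
\def\cO{\mathcal{O}}\def\cC{\mathcal{C}}\def\cE{\mathcal{E}}
\def\cI{\mathcal{I}}\def\cL{\mathcal{L}}\def\cP{\mathcal{P}}
\def\Gal{\mathrm{Gal}}\def\GL{\mathrm{GL}}\def\Ad{\mathrm{Ad}}
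\def\pr{\mathrm{pr}}
\DeclareMathOperator{\ord}{ord}
\newcommand{\mug}{{\boldsymbol\mu}}

\title[A relative Lehmer bound for $p$-supercuspidal eigenforms]{A relative Lehmer bound over the fields cut out by $p$-supercuspidal eigenforms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Weil height, Bogomolov property, relative Lehmer problem, supercuspidal eigenforms}
\subjclass[2020]{11G50, 11F80}

\begin{document}

\begin{abstract}
Let $\LL$ be the field cut out by the adelic Galois representation of an eigenform that is supercuspidal at some prime. We show that a non-zero algebraic number of degree $D$ over $\LL$ is either a root of unity or has Weil height at least $D^{-1}\exp(-C\sqrt{\log 3D})$. We prove a similar bound for the product of the heights of multiplicatively independent numbers. The exponent of $D$ is optimal, and nothing is assumed about the prime, the Hecke field, the nebentypus or the residual image.
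\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $h$ be the absolute logarithmic Weil height. In the terminology of Bombieri and Zannier \cite{BZ}, a field $\LL\subset\Qbar$ has the \emph{Bogomolov property} (B) if $h$ is bounded away from zero on the non-torsion elements of $\LL^\times$. It has the \emph{stable} property (SB) if all its finite extensions have (B). For a field with (SB), one would like to know how the bound decays with the degree of the extension. The best one can hope for is
\begin{equation}\label{eq:lehmer}
h(\alpha)\ge \frac{c(\LL)}{[\LL(\alpha):\LL]}
\end{equation}
for all non-torsion $\alpha\in\Qbar^\times$. For $\LL=\QQ$ this is Lehmer's conjecture. Up to a power of the logarithm of the degree, \eqref{eq:lehmer} was proved by Dobrowolski \cite{Dob} over $\QQ$, and by Amoroso and Zannier \cite{AZ} over abelian extensions of a number field. The versions for several multiplicatively independent numbers are due to Amoroso and David \cite{AD} over $\QQ$, and to Delsinne \cite{Del} over $\QQ^{\mathrm{ab}}$.

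We consider this question for the field $\QQ(\rho_f)$ cut out by the adelic Galois representation of an eigenform $f$. Habegger \cite{Hab} proved (B) for this field when $f$ comes from an elliptic curve over $\QQ$, and Amoroso and Terracini \cite{AT} conjectured it for all $f$. They proved it when $a_p(f)=0$ at a suitable prime with large residual image, and Piras \cite{Pir} extended their result to non-trivial nebentypus. Building on \cite{CT}, Conti, Piras and Terracini \cite[Theorem A]{CPT} then found that a supercuspidal prime can play the same role. They prove (SB) for $\QQ(\rho_f)$ when $f$ has trivial nebentypus and rational eigenvalues and is supercuspidal at an odd prime $p$. If the local $p$-adic representation is induced, they also need $p\ge5$ and a residual image containing $\mathrm{SL}_2(\FF_p)$. See \cite{Ter} for a survey. The recent results on fields of bounded root discriminant (see \cite{JT}) do not cover $\QQ(\rho_f)$, whose root discriminant is unbounded.

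Our main result keeps only the supercuspidal prime among these hypotheses, and replaces (SB) by \eqref{eq:lehmer} up to a factor $D^{o(1)}$.

\begin{maintheorem}[{cf.\ Theorem \ref{thm:modular}}]\label{thm:A}
Let $f$ be a cuspidal newform of weight at least $2$, with arbitrary level, nebentypus and Hecke field. Assume that its local component $\pi_{f,p}$ is supercuspidal for some prime $p$, and put $\LL=\QQ(\rho_f)$. There is a constant $C=C(f)$ such that every $\alpha\in\Qbar^\times$ that is not a root of unity satisfies
\[
h(\alpha)\ge\frac1D\exp\bigl(-C\sqrt{\log 3D}\bigr),\qquad D=[\LL(\alpha):\LL].
\]
\end{maintheorem}

This is the case $n=1$ of the following statement.

\begin{maintheorem}[{cf.\ Theorem \ref{thm:modular}}]\label{thm:B}
Let $f$ and $\LL$ be as in Theorem \ref{thm:A}. For every $n\geq1$ there is a constant $C=C(f,n)$ such that all multiplicatively independent $\alpha_1,\dots,\alpha_n\in\Qbar^\times$ satisfy
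\[
h(\alpha_1)\cdots h(\alpha_n)\ge\frac1D\exp\bigl(-C(\log 3D)^{n/(n+1)}\bigr),
\quad D=[\LL(\alpha_1,\dots,\alpha_n):\LL].
\]
\end{maintheorem}

Taking roots of $n$ distinct primes shows that the exponent of $D$ cannot be improved. Both theorems remain true for the compositum of the fields of finitely many forms that are supercuspidal at the same prime. They are instances of a criterion for Galois extensions of number fields, Theorem \ref{thm:general}.

As in Cantor and Straus's proof \cite{CS} of Dobrowolski's theorem, we apply the product formula to an interpolation determinant. The archimedean places cost about $\log D$ per row. The usual way to recover this loss is to use many primes, but here we control the Frobenius at one prime only. Following \cite{AZ}, we distinguish two cases according to the ramification at that prime.

If there is little ramification, we use about $J$ iterates of a single Frobenius. The Gauss congruences between the corresponding polynomials, whose first instance at $p=2$ is used by Dimitrov \cite{Dim}, become stronger at each step. For $n=1$ they give a gain of order $J^2$ per row, while heights grow only exponentially in $J$.

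If there is much ramification, we use Sen's theorem, as in \cite{CT,CPT}, but on a growing number of layers of the Lie filtration at once. The difficulty is that inertia may act on $\alpha$ through roots of unity. In \cite{Hab,CPT} this is avoided by passing from $\alpha$ to $\tau(\alpha)/\alpha^g$ for a central element $\tau$, an operation that could square $D$. We show instead that a small power of the resulting cocycle extends to a larger group, and we twist the Galois action by this extension.

Two things are not proved here. We do not remove the factor $D^{o(1)}$; doing so would prove Lehmer's conjecture. We also still need a local condition at one prime, so the conjecture of \cite{AT} remains open in general.

\subsection*{Overview of the structure.}
Section \ref{sec:prelim} collects facts about interpolation on tori, and Section \ref{sec:metric} contains the determinant estimate. In Section \ref{sec:sen} we introduce our conditions on a Galois extension and apply Sen's theorem. Section \ref{sec:orbits} treats the two cases described above, and Section \ref{sec:general} deduces the general criterion. We verify its hypotheses for eigenforms in Section \ref{sec:modular} and give examples in Section \ref{sec:examples}.

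\subsection*{Notation.}
We fix a prime $p$, possibly $2$, and an embedding $\Qbar\subset\Qbar_p$. The valuation $\ord$ on $\Qbar_p$ has $\ord(p)=1$, and $\cO$ is its valuation ring. For rational $\lambda>0$, a congruence modulo $p^\lambda$ means that the difference has valuation at least $\lambda$. We write $G_k$ for the absolute Galois group of a field $k$. Throughout, $\KK$ is a number field and $v$ is its place given by the embedding, so that $G_{\KK_v}\subset G_\KK$. The group of roots of unity is $\mug$, and $\varepsilon_p$ is the $p$-adic cyclotomic character. Finally,
\[
\cE_n(x)=\exp\bigl((\log 3x)^{n/(n+1)}\bigr)\qquad(x\ge1).
\]
Constants and powers of $\log 3x$ are bounded by powers of $\cE_n(x)$.

\section{Preliminaries}\label{sec:prelim}

Put $\TT=(\Qbar^\times)^n$ and let $[k]$ be the $k$-th power map on $\TT$. For $x\in\TT$ we set $h(x)=\sum_ih(x_i)$. Given a tuple $E=(E_1,\dots,E_n)$ of positive integers, we also set
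\[
h_E(x)=\sum_iE_i\,h(x_i).
\]
For an integer $\nu\ge1$, let $\cP_\nu$ be the space of polynomials over $\Qbar$ of degree at most $\nu E_i$ in $x_i$ for every $i$.

\begin{definition}
A finite set $Y\subset\TT$ is \emph{$\nu$-regular} (with respect to $E$) if every function $Y\to\Qbar$ is the restriction of an element of $\cP_\nu$.
\end{definition}

Subsets, translates and Galois conjugates of a $\nu$-regular set are $\nu$-regular.

\begin{lemma}\label{lem:regular}
A union of $M$ sets that are $\nu$-regular is $2M\nu$-regular. If $Y$ is $\nu$-regular, then $[k]Y$ is $2k^{n-1}\nu$-regular.
\end{lemma}

\begin{proof}
We may assume that the sets $Y_1,\dots,Y_M$ are disjoint. For $y\in Y_l$ choose $e_y\in\cP_\nu$ restricting on $Y_l$ to the indicator function of $y$. The polynomials $1-\sum_{y\in Y_l}e_y$ and $(x_i-y_i)e_y$, for $y\in Y_l$ and $1\le i\le n$, lie in $\cP_{\nu+1}$, and their common zero set is $Y_l$. A general linear combination $F_l$ of them vanishes on $Y_l$ and at no point of the other sets. For $y\in Y_l$, the polynomial $e_y\prod_{l'\ne l}F_{l'}\in\cP_{2M\nu}$ is non-zero at $y$ and vanishes on the rest of the union. This proves the first claim.

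The preimage of $[k]Y$ under $[k]$ is a union of $k^n$ translates of $Y$. The pullback of a function on $[k]Y$ is therefore interpolated by an element of $\cP_{2k^n\nu}$. Its average over $\ker[k]$ has the form $P(x_1^k,\dots,x_n^k)$ with $P\in\cP_{2k^{n-1}\nu}$.
\end{proof}

We recall two results, which are used only in Section \ref{sec:general}. For a Zariski closed set $V\subset\TT$, let $\deg V$ be the degree of its closure in $\mathbb P^n$. Let $H(V,\nu)$ be the dimension of the space of functions on $V$ given by polynomials of total degree at most $\nu$.

\begin{theorem}[Chardin \cite{Cha}, Chardin--Philippon \cite{CP}]\label{thm:hilbert}
Let $V\subsetneq\TT$ be closed and of pure dimension $r$. Then $H(V,\nu)\le\binom{\nu+r}{r}\deg V$. If $V$ is a union of irreducible components of the zero set of a family of polynomials of degree at most $\delta$, then
\[
H(V,\nu)\ge\binom{\nu-n\delta+r}{r}\deg V\qquad\text{for }\nu\ge n\delta .
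\]
\end{theorem}

\begin{theorem}[Amoroso--Viada {\cite[\S2]{AV}}]\label{thm:AV}
There is $\kappa=\kappa(n)\ge1$ for which the following holds, with $\vartheta(\delta)=\kappa\delta(\log3\delta)^\kappa$. Let $V$ be an irreducible component of the zero set in $\TT$ of a family of polynomials of degree at most $\delta$. If $V$ is not a translate of a subtorus, then the points of $V$ of height at most $1/\vartheta(\delta)$ lie on a hypersurface of degree at most $\vartheta(\delta)$ that does not contain $V$.
\end{theorem}

\section{A metric inequality for interpolation determinants}\label{sec:metric}

We will have no control on the ramification of $\LL(\alpha)/\LL$, so individual conjugates of $\alpha$ need not be $p$-adically close. The following notion of closeness for a whole set takes their place.

\begin{definition}\label{def:cluster}
Let $M\ge2$ and $\lambda\in\QQ_{>0}$. A finite set $\cC\subset(\Qbar_p^\times)^n$ is an \emph{$(M,\lambda)$-cluster} if:
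\begin{itemize}
\item[a)] for some choice of signs, all the functions $t_i=x_i^{\pm1}$ map $\cC$ into $\cO$;
\item[b)] there is a family of at most $|\cC|/M$ functions $\cC\to\cO$ such that every monomial in $t_1,\dots,t_n$ is congruent on $\cC$, modulo $p^\lambda$, to an $\cO$-linear combination of them.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:det}
Let $\cC$ be an $(M,\lambda)$-cluster. For any $P_1,\dots,P_{|\cC|}\in\cO[t_1,\dots,t_n]$,
\[
\ord\det\bigl(P_l(t(y))\bigr)_{y\in\cC,\,l}\ \ge\ \tfrac18\,\lambda M^{1/n}|\cC| .
\]
\end{lemma}

\begin{proof}
Let $r\le|\cC|/M$ be the number of functions in b), and let $R_k$ be the image of $\cO[t]$ in $(\cO/p^{k\lambda})^{\cC}$. Each $t_i$ satisfies a monic equation on $\cC$, so $R_k$ is a finitely generated $\cO$-module. The module $R_1$ is contained in a module with $r$ generators. As $\cO$ is a valuation ring, $R_1$ is itself generated by $r$ elements. Write $R_1=\cO[t]/\mathfrak a$ and let $\mathfrak b$ be the image of $\mathfrak a$ in $\overline{\FF}_p[t]$. Then $\mathfrak b$ has codimension at most $r$.

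Fix a monomial order. If $t^a$ is the leading monomial of an element of $\mathfrak b$, then $t^{ka}$ is that of an element of $\mathfrak b^k$. So if $t^b$ is outside the initial ideal of $\mathfrak b^k$, then $\prod_it_i^{\lfloor b_i/k\rfloor}$ is outside that of $\mathfrak b$. Hence $\mathfrak b^k$ has codimension at most $k^nr$. Since $R_k$ is a quotient of $\cO[t]/\mathfrak a^k$, Nakayama's lemma shows that it is generated by $k^nr$ elements.

Our matrix is thus congruent modulo $p^{k\lambda}$ to an integral matrix of rank at most $k^nr$. Its determinant has valuation at least $k\lambda(|\cC|-k^nr)$. We conclude by taking $k=\lfloor(M/2)^{1/n}\rfloor\ge M^{1/n}/4$.
\end{proof}

We give $G_\KK$ its Haar probability measure.

\begin{proposition}\label{prop:metric}
Let $Y\subset\TT$ be non-empty and $\nu$-regular. Assume that, for all $g$ in a subset of $G_\KK$ of measure at least $\theta$, the set $gY$ is a disjoint union of $(M,\lambda)$-clusters. Then
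\[
\frac{\theta\log p}{8[\KK:\QQ]}\,\lambda M^{1/n}\ \le\ \log|Y|+\nu\max_{y\in Y}h_E(y).
\]
\end{proposition}

\begin{proof}
By regularity, there are $|Y|$ monomials in $\cP_\nu$ whose values on $Y$ form a matrix with determinant $\Delta\ne0$. For each place $u$ of $\KK$, fix an absolute value $|\cdot|_u$ on $\Qbar$ above $u$ that extends a standard one on $\QQ$. For $g\in G_\KK$ we have
\[
\log|g\Delta|_u\le B_u(g)+\nu\sum_{y\in Y}\sum_iE_i\log\max\{1,|gy_i|_u\},
\]
with $B_u(g)=|Y|\log|Y|$ for archimedean $u$ and $B_u(g)=0$ otherwise.

Let $u=v$, and let $g$ be as in the statement. In each cluster of $gY$, divide the row of a point $y$ by the product of the $y_i^{\nu E_i}$ over those $i$ for which $t_i=x_i^{-1}$. The rows of that cluster become the values of a fixed list of monomials in $t$. By Laplace expansion along the clusters and Lemma \ref{lem:det}, we may take
\[
B_v(g)=-\tfrac18\lambda M^{1/n}|Y|\log p .
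\]
Integrate over $g$ and sum over $u$ with weights $[\KK_u:\QQ_u]/[\KK:\QQ]$. The left side gives $0$ by the product formula, and the result follows on dividing by $|Y|$.
\end{proof}

\section{Lie filtrations and a theorem of Sen}\label{sec:sen}

Let $\LL/\KK$ be a Galois extension containing $\mug$. Let $\GG$ be its Galois group and $I\subset\GG$ the inertia group given by our embedding. Let $\HH$ be a closed normal subgroup of $\GG$, with fixed field $\FF$.

\begin{definition}\label{def:conditions}
We consider the following conditions.
\begin{description}
\item[\rm(DVF)] $\FF/\KK$ has finite ramification index at $v$.
\item[\rm(CF)] Some $\varphi\in G_{\KK_v}$ acts on $\overline\FF_p$ as $x\mapsto x^q$, for a power $q>1$ of $p$, and restricts to a central element of $\Gal(\FF/\KK)$.
\item[\rm(LIE)] $\HH$ is a $p$-adic Lie group, and its Lie algebra $\mathfrak h$ is spanned by the $\GG$-conjugates of the Lie algebra $\mathfrak i$ of $I\cap\HH$.
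\item[\rm(CE)] The differential of $\varepsilon_p$ is non-zero on the center of $\mathfrak h$.
\end{description}
\end{definition}

These are modelled on the conditions of \cite[\S\S3--4]{CPT}, but we do not ask that the extension be locally totally ramified or that inertia contain a central element. We assume them until the end of Section \ref{sec:general}. The letter $C$ and the constants implied by $\ll$ depend only on these data and on $n$.

The conditions are preserved if $\HH$ is replaced by an open subgroup $\HH'$ that is normal in $\GG$. Only (CF) needs an argument. Some power $\varphi'$ of $\varphi$ centralizes the finite group $\HH/\HH'$. In $\GG/\HH'$, every conjugate of $\varphi'$ has the form $\eta\varphi'$ with $\eta\in\HH/\HH'$. So the $[\HH:\HH']$-th power of $\varphi'$ is central there.

A compact $p$-adic Lie group has a characteristic open uniform subgroup; see \cite[Chapters 4, 8 and 9]{DDMS} for this and the facts that follow. We may therefore assume that $\HH=\exp\cL$ is uniform, with $\cL\subset\mathfrak h$ a $\GG$-stable lattice. Put
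\[
d=\dim\mathfrak h,\quad \HH_a=\exp(p^a\cL),\quad \LL_a=\LL^{\HH_a},\quad I_a=I\cap\HH_a,\quad \cI=\mathfrak i\cap\cL .
\]
The group $\HH_{a+k}$ consists of the $p^k$-th powers in $\HH_a$ and has index $p^{dk}$ in it. The logarithm gives $\GG$-equivariant group isomorphisms
\begin{equation}\label{eq:abelian}
\HH_a/\HH_b\simeq\cL/p^{b-a}\cL\qquad(a\le b\le2a).
\end{equation}
After multiplying $\cL$ by a large power of $p$, we have $I_a=\exp(p^a\cI)$ for all $a\geq0$, and $\varepsilon_p(\HH)\subset1+2p\ZZ_p$. In particular $\mug_{p^a}\subset\LL_a$.

Let $L_a\subset\Qbar_p$ be the compositum of $\LL_a$ and the maximal unramified extension of $\KK_v$. It is Galois over $\KK_v$, and the image of $G_{L_a}$ in $\GG$ is $I_a$. By (DVF) it is discretely valued, with residue field $\overline\FF_p$. Let $e$ be the absolute ramification index of $L_0$.

\begin{lemma}\label{lem:c}
There is an integer $c\ge1$ with the following properties.
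\begin{itemize}
\item[(i)] There is $\tau$ in the center of $\HH$ such that, for all $a\geq 0$, every element of $\mug_{p^\infty}$ fixed by $\tau^{p^a}$ lies in $\mug_{p^{a+c}}$.
\item[(ii)] $p^c\cL\subset\sum_{g\in\GG}\Ad(g)\cI$.
\item[(iii)] If $c\le a\le b$, $\sigma\in G_{L_a}$ and $y\in L_b^\times$, then $\ord(\sigma y/y-1)\ge p^{-d(b-a)-c}$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), take the exponential of a central element of $\cL$ on which the differential of $\varepsilon_p$ is non-zero. Part (ii) follows from (LIE).

For (iii) we use Sen's theorem \cite{Sen} over the completion of $L_0$; for the version with a perfect residue field see \cite[Theorem 7.1]{Pro} or \cite[Theorem 2.1]{CPT}. It gives $c_0>0$ such that the upper ramification groups of $I_0$ satisfy
\[
I_0(ae+c_0)\subset I_a\subset I_0(ae-c_0)\qquad(a\ge0).
\]
Fix an integer $a_0\ge(2c_0+1)/e$. Let $a_0\le a\le b$, $Q=I_0/I_b=\Gal(L_b/L_0)$ and $u=ae-c_0$. For $s\ge u-1$ we have $Q(s)\subset I_{a-a_0}/I_b$. The lower index of $Q(u)$ is therefore
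\[
\psi(u)=\int_0^u[Q:Q(s)]\,ds\ \ge\ [I_0:I_{a-a_0}].
\]
Since $\sigma$ restricts to an element of $Q(u)$, we get from \cite[Chapter IV]{Ser}
\[
\ord(\sigma y/y-1)\ge\frac{\psi(u)}{e|Q|}\ge\frac1{e\,[I_{a-a_0}:I_b]}\ge e^{-1}p^{-d(b-a+a_0)}.\qedhere
\]
\end{proof}

\section{A lower bound for Galois orbits}\label{sec:orbits}

By an \emph{orbit}, with no group specified, we mean a $G_\LL$-orbit in $\TT$. Both $\GG$ and the group $\mug^n$ of torsion points act on the set of orbits. An orbit $X$ is \emph{primitive} if $\zeta X\ne X$ for all $\zeta\in\mug^n\setminus\{1\}$.

Two orbits that meet are equal. It follows that $[k]$ is injective on a primitive orbit, and that for any two orbits
\begin{equation}\label{eq:meet}
[k]X\cap[k]X'\ne\emptyset\quad\Longrightarrow\quad X'=\zeta X\ \text{ for some }\zeta\in\mug_k^n .
\end{equation}
Primitivity is preserved by conjugation, by torsion translation and, by \eqref{eq:meet}, by the maps $[k]$.

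\begin{theorem}\label{thm:orbit}
Let $X$ be a primitive orbit of $D$ non-torsion points that is $1$-regular with respect to $E$. The common value $h_E(X)$ of $h_E$ on $X$ satisfies
\[
h_E(X)\ge\cE_n(D)^{-C},
\]
with $C$ independent of $X$ and $E$.
\end{theorem}

The proof occupies the rest of this section.

\subsection{The cocycle attached to an orbit}
Put $\theta=|\GL_d(\ZZ/p^{c+1}\ZZ)|^{-1}$, and let $j$ be the least integer greater than $c$ such that
\begin{equation}\label{eq:j}
\frac{\theta\log p}{8[\KK:\QQ]}\,p^{(j-c)/n}\ge1+\log(p^{dj}D).
\end{equation}
Then $p^j\ll(\log3D)^n$. Consider the open subgroup
\[
S=\{\sigma\in\HH\mid \sigma X=\zeta X\text{ for some }\zeta\in\mug_{p^\infty}^n\},
\]
and let $m\ge0$ be the least integer with $\HH_m\subset S$. By \eqref{eq:meet}, $S$ does not change if $X$ is replaced by $\xi[p^k]X$ with $\xi\in\mug_{p^\infty}^n$. As $X$ is primitive, the equation $\sigma X=z(\sigma)X$ defines a cocycle $z\colon S\to\mug_{p^\infty}^n$.

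Let $\tau_m=\tau^{p^m}\in S$. Translating $X$ by $\xi$ multiplies $z(\sigma)$ by $\sigma\xi/\xi$. Since $\varepsilon_p(\tau_m)\ne1$, we can choose $\xi$ so that $z(\tau_m)=1$, and this affects neither the hypotheses nor the conclusion of the theorem. Now
\[
z(\sigma)=z(\sigma\tau_m)=z(\tau_m\sigma)=\tau_m(z(\sigma))\qquad(\sigma\in S),
\]
so $z$ is killed by $p^{m+c}$ by Lemma \ref{lem:c}(i). (This is the argument of Sah's lemma.) We put
\[
X_1=[p^{2j+c}]X .
\]
The cocycle of $X_1$ is $z_1=z^{p^{2j+c}}$. It is trivial if $m\le2j$, and killed by $p^{m-2j}$ otherwise.

\subsection{The case $m\le 2j$: iterating a Frobenius}
Here $X_1$ is stable under $S$. The set $X_2=G_\FF X_1$ is a union of $[\HH:S]\le p^{2dj}$ orbits. By \eqref{eq:meet}, two of them whose images under some $[p^k]$ meet belong to the same coset of $S$, and hence are equal. So every $[p^k]$ is injective on $X_2$.

\begin{lemma}\label{lem:frob}
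Let $J\ge2$, and let $\Omega\subset\TT$ be a $G_{L_0}$-orbit of non-torsion points on which every $[p^k]$ is injective. Then
\[
\cC=\bigcup_{J\le i<2J}\varphi^{-i}[q^{i+J}]\Omega
\]
is a $(J,J/e)$-cluster.
\end{lemma}

\begin{proof}
Let $r=|\Omega|$. Different values of $i$ give points of different heights, so $|\cC|=Jr$. Pick $x\in\Omega$, and choose signs so that every $t_l=x_l^{\pm1}$ is integral at $x$. It is then integral on $\cC$.

Let $\pi$ be a uniformizer of $L_0(x)$, and let $W$ be the ring of integers of the maximal unramified extension of $\QQ_p$. The ring of integers of $L_0(x)$ is $W[\pi]$, so $t_l(x)=T_l(\pi)$ with $T_l\in W[U]$. The points of $\cC$ correspond to the pairs $(i,\pi')$, where $\pi'$ is one of the $r$ conjugates of $\pi$ over $L_0$. Define $u\colon\cC\to\cO$ by
\[
u(i,\pi')=\varphi^{-i}(\pi')^{q^i}.
\]
Since $\varphi(w)\equiv w^q\pmod p$ for $w\in W$, we have $\varphi^{-i}(T_l(\pi'))^{q^i}\equiv T_l(u(i,\pi'))\pmod p$. Raising to the power $q^J$ gives
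\begin{equation}\label{eq:curve}
t_l\equiv T_l(u)^{q^J}\pmod{p^J}\qquad\text{on }\cC .
\end{equation}

For $i\geq0$ put $P_i(U)=\prod_{\pi'}\bigl(U-\varphi^{-i}(\pi')^{q^i}\bigr)$. Let $\mathbf s_i$ be the vector of elementary symmetric functions of its roots; its entries are integers of $L_0$. We have $\mathbf s_{i+1}=\varphi^{-1}\Phi(\mathbf s_i)$, where $\Phi$ is the polynomial map over $\ZZ$ that gives the elementary symmetric functions of the $q$-th powers. Modulo $p$, the map $\Phi$ raises each coordinate to the power $q$.

Let $\mathfrak m$ be the maximal ideal of the integers of $L_0$. Then $\varphi^{-1}\Phi$ is the identity modulo $\mathfrak m$, and for $k\ge1$ it sends vectors congruent modulo $\mathfrak m^k$ to vectors congruent modulo $\mathfrak m^{k+1}$. Therefore $\mathbf s_{i+1}\equiv\mathbf s_i\pmod{\mathfrak m^{i+1}}$. So $P_i\equiv P_J\pmod{\mathfrak m^J}$ for $i\geq J$, and $P_J(u)\equiv0\pmod{p^{J/e}}$ on all of $\cC$. Together with \eqref{eq:curve}, this shows that the $r$ functions $1,u,\dots,u^{r-1}$ satisfy Definition \ref{def:cluster} b).
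\end{proof}

Let $J$ be the least integer at least $2$ such that
\[
\frac{\log p}{8e[\KK:\QQ]}\,J^{1+1/n}\ge1+\log(Jp^{2dj}D).
\]
Then $J\ll(\log3D)^{n/(n+1)}$. Consider the disjoint union
\[
Y=\bigcup_{J\le i<2J}\varphi^{-i}[q^{i+J}]X_2 .
\]
Since $X_2$ is stable under $G_\FF$, condition (CF) shows that for every $g\in G_\KK$ the set $gY$ is given by the same formula with $gX_2$ in place of $X_2$. Splitting $gX_2$ into $G_{L_0}$-orbits and applying Lemma \ref{lem:frob}, we write $gY$ as a disjoint union of $(J,J/e)$-clusters.

We have $|Y|\le Jp^{2dj}D$, and $h_E\le C^{J+j}h_E(X)$ on $Y$. By Lemma \ref{lem:regular}, $Y$ is $\nu$-regular with $\nu\le C^{J+j}$. Proposition \ref{prop:metric} gives $1\le C^{2(J+j)}h_E(X)$, which proves Theorem \ref{thm:orbit} in this case.

\subsection{The case $m>2j$: twisting the action of inertia}
Put $a=m-j$, so that $c<a$ and $m\le2a$. The values of $z_1$ are killed by $p^{m-2j}$. Its restriction to $\HH_m$ is therefore a homomorphism, and is trivial on $\HH_{m+(m-2j)}=\HH_{2a}$. By \eqref{eq:abelian}, the group $\HH_a/\HH_{2a}$ is abelian of exponent $p^a$. So $z_1|_{\HH_m}$ extends to a homomorphism
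\[
\chi\colon\HH_a/\HH_{2a}\longrightarrow\mug_{p^a}^n .
\]
Since $\mug_{p^a}\subset\LL_a$, Kummer theory gives $\gamma\in\TT$ with $\sigma\gamma=\chi(\sigma)\gamma$ for all $\sigma\in G_{\LL_a}$. We define a twisted action of $G_{\LL_a}$ on $\TT$ by
\[
\sigma*x=\chi(\sigma)^{-1}\sigma x=\gamma\,\sigma(x/\gamma).
\]
It preserves heights, whatever the height of $\gamma$ may be. It permutes the orbits, and $G_{\LL_m}*X_1=X_1$. Put
\[
X_2=G_{\LL_a}*X_1,\qquad s=dj+c,\qquad Y=[p^s]X_2 .
\]
The set $X_2$ is a union of at most $p^{dj}$ primitive orbits. Each is a torsion translate of a conjugate of $X_1$, and is stable under the twisted action of $G_{\LL_m}$.

We call $g\in G_\KK$ \emph{good} if $[I_a:I_a\cap gSg^{-1}]\ge p^{j-c}$.

\begin{lemma}\label{lem:good}
The good elements have measure at least $\theta$.
\end{lemma}

\begin{proof}
Identify $\HH_a/\HH_m$ with $\cL/p^j\cL$ by \eqref{eq:abelian}, and let $\cL_S\subset\cL$ be the preimage of $(S\cap\HH_a)/\HH_m$. The minimality of $m$ says that $p^{j-1}\cL\not\subset\cL_S$. By Lemma \ref{lem:c}(ii), there is $g$ with
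\[
p^{j-1-c}\Ad(g)^{-1}\cI\not\subset\cL_S .
\]
As $p^j\cL\subset\cL_S$, this condition depends only on $\Ad(g)$ modulo $p^{c+1}$. It thus holds on a set of measure at least $\theta$. For such $g$, the image of $g^{-1}I_ag$ in $\cL/\cL_S$ is a $p$-group not killed by $p^{j-1-c}$, so $g$ is good.
\end{proof}

\begin{lemma}\label{lem:inertia}
If $g$ is good, then $gY$ is a disjoint union of $(p^{j-c},1)$-clusters.
\end{lemma}

\begin{proof}
The set $gY$ is obtained by the same construction from $gX_1$, the group $gSg^{-1}$ and the homomorphism $\sigma\mapsto g\chi(g^{-1}\sigma g)$. So we may assume that $g=1$. The sets
\[
\cC=[p^s](G_{L_a}*x),\qquad x\in X_2,
\]
partition $Y$, because they are the $G_{L_a}$-orbits for the action twisted by $\chi^{p^s}$. Fix $x$, and put
\[
r=|G_{L_m}*x|=[L_m(x/\gamma):L_m].
\]

We first show that $|\cC|\ge p^{j-c}r$. Let $X_x\subset X_2$ be the orbit containing $x$; it contains $G_{L_m}*x$. For each $\sigma\in G_{L_a}$ the map $[p^s]$ is injective on $\sigma*X_x$, so $\cC$ has at least $r$ points in $[p^s](\sigma*X_x)$. Suppose that the sets $[p^s](\sigma*X_x)$ and $[p^s](\sigma'*X_x)$ meet. By \eqref{eq:meet}, the image of $\sigma^{-1}\sigma'$ lies in a conjugate of $S\cap\HH_a$ by an element of $\HH_a$. This conjugate is $S\cap\HH_a$ itself, since $\HH_a/\HH_m$ is abelian. We thus obtain at least $[I_a:I_a\cap S]\ge p^{j-c}$ disjoint sets, as required.

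It remains to find $r$ functions as in Definition \ref{def:cluster} b). Each coordinate has constant valuation on $G_{L_a}*x$. Choose signs so that the $t_i$ are integral there. Let $\pi$ be a uniformizer of $L_m(x/\gamma)$, which is totally ramified over $L_m$. A monomial in $t$ is a Laurent monomial $x^b$ with $b\in\ZZ^n$, and at our point we can write
\[
x^b=\gamma^b\sum_{k=0}^{r-1}y_k\pi^k,\qquad y_k\in L_m .
\]
The non-zero terms have distinct valuations and $x^b\in\cO$. So every $A_k=\gamma^by_k\pi^k$ lies in $\cO$. For $\sigma\in G_{L_a}$ we have
\[
(\sigma*x)^b=\sum_{y_k\ne0}A_k\,\frac{\sigma y_k}{y_k}\Bigl(\frac{\sigma\pi}{\pi}\Bigr)^k .
\]
By Lemma \ref{lem:c}(iii), $\ord(\sigma y_k/y_k-1)\ge p^{-s}$. Since the $p^s$-th power map is additive modulo $p$, we get
\[
\bigl([p^s](\sigma*x)\bigr)^b\equiv\sum_{k=0}^{r-1}A_k^{p^s}\Bigl(\frac{\sigma\pi}{\pi}\Bigr)^{kp^s}\pmod p .
\]
Choose one $\sigma$ for each point of $\cC$. The $r$ functions $(\sigma\pi/\pi)^{kp^s}$ are independent of $b$ and have the required property.
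\end{proof}

We have $|Y|\le p^{dj}D$, and $h_E\le C^jh_E(X)$ on $Y$. By Lemma \ref{lem:regular}, $Y$ is $\nu$-regular with $\nu\le C^j$. Proposition \ref{prop:metric}, the last two lemmas and \eqref{eq:j} give $1\le C^{2j}h_E(X)$. Since $p^j\ll(\log3D)^n$, this completes the proof of Theorem \ref{thm:orbit}.\qed

\section{The relative Lehmer bound}\label{sec:general}

We first remove the assumption of primitivity.

\begin{proposition}\label{prop:isolated}
Let $\beta\in\TT$ be a non-torsion point. Assume that it is isolated in the zero set of a family of polynomials over $\LL$ of degree at most $\delta$. Then $h(\beta)\ge\delta^{-1}\cE_n(\delta)^{-C}$.
\end{proposition}

\begin{proof}
Write $\|a\|=\sum_i|a_i|$ for $a\in\ZZ^n$. All points of the orbit $X$ of $\beta$ are isolated. By Theorem \ref{thm:hilbert} with $r=0$, the monomials $x^a$ with $\|a\|\le n\delta$ span the functions on $X$. In particular $|X|\ll\delta^n$.

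Let $T$ be the finite group of torsion points that stabilize $X$, and let $\Lambda\subset\ZZ^n$ be the lattice of those $a$ for which $x^a$ is trivial on $T$. Since $T$ acts freely on $X$, all its characters occur in the functions on $X$. So every class of $\ZZ^n/\Lambda$ has a representative of norm at most $n\delta$. By Schreier's lemma, $\Lambda$ is generated by vectors of norm at most $2n\delta+1\le3n\delta$.

A Hermite-reduced basis $b_1,\dots,b_n$ of $\Lambda$ satisfies
\[
|k_l|\,\|b_l\|\le c_n\Bigl\|\sum_ik_ib_i\Bigr\|\qquad(k\in\ZZ^n,\ 1\le l\le n),
\]
with $c_n$ depending only on $n$. Put $E_i=2\lfloor3n\delta c_n/\|b_i\|\rfloor$. A vector of $\Lambda$ of norm at most $3n\delta$ has coordinates $|k_i|\le E_i/2$. As these vectors generate $\Lambda$, every $E_i$ is positive.

The isogeny $x\mapsto(x^{b_1},\dots,x^{b_n})$ has kernel $T$. It maps $X$ onto a primitive orbit $X'$ of non-torsion points. By averaging over $T$, the functions on $X'$ are spanned by the Laurent monomials with exponents $|k_i|\le E_i/2$. Multiplying these by a fixed monomial shows that $X'$ is $1$-regular with respect to $E$. Finally,
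\[
h_E(X')\le\sum_iE_i\|b_i\|\,h(\beta)\ll\delta\,h(\beta),
\]
and we apply Theorem \ref{thm:orbit}.
\end{proof}

For $\alpha\in\TT$, let $\omega_\LL(\alpha)$ be the least degree of a non-zero polynomial over $\LL$ that vanishes at $\alpha$. This is the obstruction index of \cite{AD}.

\begin{theorem}\label{thm:general}
Let $\LL/\KK$ be a Galois extension containing $\mug$ that satisfies \textup{(DVF)}, \textup{(CF)}, \textup{(LIE)} and \textup{(CE)} for some $\HH$. For every $n$ there is a constant $C$ with the following property. If $\alpha\in\TT$ has multiplicatively independent coordinates, $\omega=\omega_\LL(\alpha)$ and $D=[\LL(\alpha):\LL]$, then
\begin{itemize}
\item[a)] $h(\alpha)\ge\omega^{-1}\cE_n(\omega)^{-C}$;
\item[b)] $h(\alpha_1)\cdots h(\alpha_n)\ge D^{-1}\cE_n(D)^{-C}$.
\end{itemize}
\end{theorem}

\begin{proof}
For $n=1$, both parts are Proposition \ref{prop:isolated} applied to the minimal polynomial of $\alpha$. For general $n$ we use a descent in the style of \cite{AV}.

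a) Put $\delta_0=\omega$ and $\delta_{i+1}=\lceil4^nn!\,\vartheta(\delta_i)\rceil$, with $\vartheta$ as in Theorem \ref{thm:AV}. Then $\delta_n\ll\omega(\log3\omega)^C$, so we may assume that $h(\alpha)\le1/\delta_n$. Let $Z_i\subsetneq\TT$ be the zero set of all polynomials over $\LL$ of degree at most $\delta_i$ that vanish at $\alpha$. Choose irreducible components $V_i$ of $Z_i$ over $\Qbar$ with
\[
\alpha\in V_n\subset\dots\subset V_0 .
\]
Their dimensions lie between $0$ and $n-1$, so $V_i=V_{i+1}$ for some $i<n$. Write $r=\dim V_i$, $\delta=\delta_i$ and $\delta'=\delta_{i+1}$.

We claim that $V_i$ is a translate of a subtorus. Suppose not; then $r\geq1$. Let $X$ be the orbit of $\alpha$, and $V$ the union of the $G_\LL$-conjugates of $V_i$. By Theorem \ref{thm:AV}, applied to each component of $V$, and by B\'ezout's theorem, $X$ lies in a closed set $V'$ of pure dimension $r-1$ with $\deg V'\le\vartheta(\delta)\deg V$. The ideal of $X$ is defined over $\LL$ and $V\subset Z_{i+1}$. So every polynomial of degree at most $\delta'$ that vanishes on $X$ vanishes on $V$, and
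\[
H(V,\delta')=H(X,\delta')\le H(V',\delta').
\]
As $V$ is a union of components of $Z_i$ and $\delta'\ge2n\delta$, Theorem \ref{thm:hilbert} gives
\[
\frac{(\delta'/2)^r}{r!}\le\binom{\delta'-n\delta+r}{r}\le\vartheta(\delta)\binom{\delta'+r-1}{r-1}\le\vartheta(\delta)(2\delta')^{r-1}.
\]
This contradicts the definition of $\delta'$. Hence $V_i=\alpha B$ for a subtorus $B$ of dimension $r<n$.

If $r=0$, we apply Proposition \ref{prop:isolated} to $\alpha$. Otherwise, parametrize $B$ by $w\mapsto(w^{a_1},\dots,w^{a_n})$ with $a_l\in\ZZ^r$. Renumber the coordinates so that $|\det(a_1,\dots,a_r)|$ is as large as possible. By Cramer's rule, each $a_l$ is a combination of $a_1,\dots,a_r$ with rational coefficients in $[-1,1]$. So the projection $\pr$ to the first $r$ coordinates restricts to an isogeny on $B$, and $h(y)\le n\,h(\pr(y))$ for $y\in B$.

The other components of $Z_i$ meet $\alpha B$ in a set of dimension less than $r$. Choose $\zeta\in\mug^r$ outside the projection of this set, and $\beta\in\alpha B$ with $\pr(\beta)=\zeta$. Then $h(\beta)\le(n+1)h(\alpha)$. The point $\beta$ is not torsion, because $\alpha$ lies in no torsion translate of $B$. It is isolated in $Z_i\cap\pr^{-1}(\zeta)$, which is defined over $\LL$ by equations of degree at most $\delta$. Proposition \ref{prop:isolated} now proves a).

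b) Write $h_l=h(\alpha_l)$. By induction on $n$, we may discard any coordinate with $h_l>1$. So assume that $h_1\le\dots\le h_n\le1$. Put $k_l=\lceil h_l/h_1\rceil$, and choose $\beta\in\TT$ with $\beta_l^{k_l}=\alpha_l$. Then $h(\beta)\le nh_1$. Counting monomials gives $\omega_\LL(\beta)\le n(Dk_1\cdots k_n)^{1/n}$. Since $k_lh_1\le2h_l$, we obtain
\[
\bigl(\omega_\LL(\beta)\,h(\beta)\bigr)^n\le(2n^2)^n\,D\,h_1\cdots h_n .
\]
The case $n=1$ shows that $k_l\ll D^2$, so $\log3\omega_\LL(\beta)\ll\log3D$. We conclude by applying a) to $\beta$.
\end{proof}

\section{Supercuspidal forms}\label{sec:modular}

\subsection{The $p$-adic representations}
At $p$ we only need the Hodge--Tate weights to be distinct.

\begin{proposition}\label{prop:padic}
Let $\rho$ be a finite direct sum of irreducible continuous representations of $G_\QQ$ over finite extensions of $\QQ_p$. Assume that each summand is Hodge--Tate at $p$, with weights of multiplicity one over its coefficient field. Let $\FF/\QQ$ be a Galois extension satisfying \textup{(DVF)} and \textup{(CF)} at $p$. Then Theorem \ref{thm:general} applies to $\LL=\FF\,\QQ(\mug)\,\QQ(\rho)$.
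\end{proposition}

\begin{proof}
Add $\varepsilon_p$ to the summands of $\rho$, and adjoin to $\FF$ the roots of unity of order prime to $p$. The hypotheses are preserved, and now $\LL=\FF\,\QQ(\rho)$. The group $\HH=\Gal(\LL/\FF)$ embeds in $\rho(G_\QQ)$, so it is a $p$-adic Lie group. Let $\mathfrak g$ be the Lie algebra of $\rho(G_\QQ)$ over $\QQ_p$. It is reductive, because $\rho$ is semisimple. By (DVF), $\mathfrak i$ is the Lie algebra of the image of inertia under $\rho$. Its conjugates span an ideal $\mathfrak n$ of $\mathfrak g$, and $\mathfrak n\subset\mathfrak h\subset\mathfrak g$. Let $\mathfrak c$ be a complementary ideal to $\mathfrak n$. We show that $\mathfrak c=0$.

Let $V$ be a summand of $\rho$, with coefficient field $K$. The elements of $\mathfrak c$ act $K$-linearly on $V$ and commute with an open subgroup of inertia. They therefore preserve the Hodge--Tate decomposition of $V\otimes_{\QQ_p}\mathbb C_p$, whose non-zero pieces have rank one over $K\otimes_{\QQ_p}\mathbb C_p$. It follows that $\mathfrak c$ is abelian.

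If $\mathfrak c\ne0$, some non-zero Lie algebra homomorphism $\mathfrak g\to\QQ_p$ vanishes on $\mathfrak n$. Integrating it on an open subgroup gives a $\ZZ_p$-extension of a number field in which all inertia groups above $p$ are finite, hence trivial. A $\ZZ_p$-extension is also unramified outside $p$, so this contradicts the finiteness of the class number.

Thus $\mathfrak n=\mathfrak h=\mathfrak g$, which gives (LIE). The differential of $\varepsilon_p$ is non-zero and vanishes on $[\mathfrak g,\mathfrak g]$. Since $\mathfrak g$ is reductive, it is non-zero on the center, which gives (CE).
\end{proof}

\subsection{The representations outside $p$}
Let $f$ be a cuspidal newform of weight $k\ge2$. For each finite place $\mathfrak l$ of its Hecke field, let $\rho_{f,\mathfrak l}$ be the associated two-dimensional representation of $G_\QQ$. Put $\rho_f=\prod_{\mathfrak l}\rho_{f,\mathfrak l}$ and $\rho_f^{(p)}=\prod_{\mathfrak l\nmid p}\rho_{f,\mathfrak l}$. The next lemma comes from \cite[\S5]{CPT} and \cite{AT}. We include the proof to make clear that it holds for every $p$.

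\begin{lemma}\label{lem:outside}
Assume that $\pi_{f,p}$ is supercuspidal, or that $p$ does not divide the level and $a_p(f)=0$. Then $\QQ(\rho_f^{(p)})$ is finitely ramified at $p$, and every Frobenius element $\varphi_1\in G_{\QQ_p}$ has a positive power that is central in $\Gal(\QQ(\rho_f^{(p)})/\QQ)$.
\end{lemma}

\begin{proof}
In the second case each $\rho_{f,\mathfrak l}$ with $\mathfrak l\nmid p$ is unramified at $p$. The matrix $\rho_{f,\mathfrak l}(\varphi_1)$ has trace zero, so its square is scalar.

In the first case, the Langlands parameter of $\pi_{f,p}$ is an absolutely irreducible representation of the Weil group of $\QQ_p$, with finite image on inertia. By Carayol's theorem \cite[Th\'eor\`eme (A)]{Car}, the restrictions to the Weil group of the $\rho_{f,\mathfrak l}$ with $\mathfrak l\nmid p$ all arise from this parameter, suitably normalized, by extension of scalars. So inertia acts on all of them through one finite quotient. A power of $\varphi_1$ that centralizes this quotient is scalar in each of them, by Schur's lemma.
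\end{proof}

\subsection{The adelic representations}

\begin{theorem}\label{thm:modular}
Let $f_1,\dots,f_t$ be cuspidal newforms of weight at least $2$, each satisfying one of the hypotheses of Lemma \ref{lem:outside} at the same prime $p$. Then the bounds \textup{a)} and \textup{b)} of Theorem \ref{thm:general} hold for
\[
\LL=\QQ(\mug)\,\QQ(\rho_{f_1})\cdots\QQ(\rho_{f_t}),
\]
and hence for every subfield of it.
\end{theorem}

\begin{proof}
Let $\FF$ be the compositum of the fields $\QQ(\rho_{f_i}^{(p)})$. By Lemma \ref{lem:outside} it satisfies (DVF), and it satisfies (CF) with $\varphi$ a sufficiently divisible power of $\varphi_1$. Let $\rho$ be the sum of the $\rho_{f_i,\mathfrak l}$ with $\mathfrak l\mid p$. Each summand is irreducible \cite[Theorem 2.3]{Rib}. It is Hodge--Tate with the distinct weights $0$ and $k_i-1$, where $k_i$ is the weight of $f_i$ \cite{Fal}. So Proposition \ref{prop:padic} applies. Passing to a subfield can only increase $\omega$ and $D$, and the lower bounds decrease in these quantities.
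\end{proof}

Theorems \ref{thm:A} and \ref{thm:B} are part b) for $t=1$ and the subfield $\QQ(\rho_{f_1})$.

\section{Examples}\label{sec:examples}

For trivial nebentypus, the hypothesis can often be read from the level.

\begin{corollary}
Assume that some prime divides $N$ with an odd exponent at least $3$. Then Theorems \ref{thm:A} and \ref{thm:B} apply to every newform in $S_k(\Gamma_0(N))$, for every $k\ge2$.
\end{corollary}

\begin{proof}
With trivial central character, a principal series representation has even conductor exponent. A special representation has conductor exponent equal to $1$ or even. So the local component at this prime is supercuspidal.
\end{proof}

\begin{ex}
The corollary covers all newforms of level $\Gamma_0(8)$, such as $\eta(2z)^4\eta(4z)^4$ in weight $4$. These are supercuspidal only at $2$. It also covers all newforms of level $\Gamma_0(125)$, whose Hecke fields are never $\QQ$ by \cite[\S6]{CPT}. Neither family satisfies the hypotheses of \cite[Theorem A]{CPT}.
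\end{ex}

\begin{ex}
Let $A$ be an elliptic curve over $\QQ$. By Elkies \cite{Elk}, it has a good prime $p$ with $a_p=0$. Theorem \ref{thm:modular} therefore applies to $\LL=\QQ(A_{\mathrm{tors}})$ with no hypothesis on $A$. The case $n=D=1$ is the theorem of Habegger \cite{Hab} on the Weil height.
\end{ex}

\end{document}
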